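# Arthur's multiplicity formula for $G_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the split group of type $G_2$ over a number field. We prove Arthur's multiplicity formula for the full near equivalence class of every discrete Arthur parameter of $G$. The main new cases are the stable parameters and the long root parameters. These classes exhaust the part of the discrete spectrum that transfers weakly to $\mathrm{GL}_7$. Any other discrete automorphic representation is cuspidal and has a standard $L$-function vanishing at $s=1$. We do not prove that there are none.

## 1. Results

### 1.1. Parameters

Let $F$ be a number field. A *family* is a collection $c=(c_v)$ of semisimple classes in $G_2(\mathbb C)$, taken up to equality at almost all places. Let $L^2_c$ be the part of the discrete spectrum of $G$ with Satake family $c$. For a class or local $L$-parameter $x$ valued in $G_2(\mathbb C)$, put $x^\sharp=\mathrm{Std}(x)\oplus1$, of dimension $8$.

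We say that $c$ *has parameter* $\Psi$ if $c^\sharp$ is the Satake family of an Arthur parameter $\Psi=\boxplus\,\mu_i[d_i]$ of split $\mathrm{SO}_8$, not necessarily discrete. Here the $\mu_i$ are unitary cuspidal, and $\Psi$ is unique by Jacquet–Shalika. It is *generic* if all $d_i=1$. We write $1\subset\Psi$ if $1[1]$ is a summand.

A *Levi family* comes from a unitary discrete automorphic representation $\tau$ of a proper Levi subgroup of $G$. For the torus $T$ and the two Levi subgroups $M_1,M_2\cong\mathrm{GL}_2$, the parameters are
$$\boxplus_{i=1}^3(\chi_i\boxplus\chi_i^{-1})\boxplus1\boxplus1\quad(\chi_1\chi_2\chi_3=1),$$
$$\tau\boxplus\tau^\vee\boxplus\omega_\tau\boxplus\omega_\tau^{-1}\boxplus1\boxplus1,\qquad \tau\boxplus\tau^\vee\boxplus\mathrm{Ad}\,\tau\boxplus1 .$$

A parameter $R$ of $\mathrm{PGL}_3$ gives a family with $\Psi=R\boxplus R^\vee\boxplus1\boxplus1$. A parameter of $\mathrm{SO}_4$ is given by a pair $(\sigma_1,\sigma_2)$ of parameters of $\mathrm{GL}_2$ with inverse central characters. It gives $\Psi=(\sigma_1\boxtimes\sigma_2)\boxplus\mathrm{Ad}\,\sigma_1\boxplus1$.

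Let $A=\mathrm{PGSO}_8$. Its dual group $\mathrm{Spin}_8(\mathbb C)$ contains $G_2(\mathbb C)$, so families are also Satake families for $A$.

The *discrete parameters* $\psi$ of $G$ are the following families. There are two generic types, both with $\varepsilon_\psi=1$.

- **Endoscopic:** $c$ comes from a cuspidal $R$, or from a pair of cuspidal $\sigma_i$, and is not a Levi family. The group $\mathcal S_\psi$ is given in [T1].
- **Stable:** $c$ occurs in the discrete spectrum of $A$, its parameter is generic and contains $1$, and $c$ is not endoscopic. Here $\mathcal S_\psi=1$.

There are four non-generic types. Below, $\sigma$ is cuspidal on $\mathrm{PGL}_2$, and $E$ is an étale cubic $F$-algebra with two-dimensional Galois representation $\rho_E$.

| type | $\Psi$ | $\mathcal S_\psi$ | $\varepsilon_\psi(s)$ for $s\ne1$ |
|---|---|---|---|
| long root | $\sigma[2]\boxplus\mathrm{Ad}\,\sigma\boxplus1$ | $\mathbb Z/2$ | $\varepsilon(\frac12,\mathrm{Sym}^3\sigma)$ |
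| short root | $\sigma[2]\boxplus[3]\boxplus1$ | $\mathbb Z/2$ | $\varepsilon(\frac12,\sigma)$ |
| subregular | $\rho_E[3]\boxplus\det\rho_E\boxplus1$ | $\mathrm{Aut}_F(E)$ | $1$ |
| regular | $[7]\boxplus1$ | $1$ | |

Let $s_\psi$ be the image of $-1$ in Arthur's $\mathrm{SL}_2$. It is nontrivial exactly in the two root cases.

Write $\pi_{\psi_v}(\rho)$ for the part of the local packet attached to $\rho\in\mathrm{Irr}\,\mathcal S_{\psi_v}$. For generic $\psi$ we use the $L$-packets of Langlands and Gan–Savin [GS]. For non-generic $\psi$ and finite $v$ we use Takanashi's packets [T2].

### 1.2. Statements

**Theorem A.** *Let $\psi$ be a discrete parameter, with family $c$.*

1. *If $\psi$ is stable, then at every place there is a unique $L$-parameter $\psi_v$ of $G$ with $\psi_v^\sharp=\Psi_v$.*
2. *If $\psi$ is non-generic and $v$ is archimedean, there are representations $\pi_{\psi_v}(\rho)$ of finite length, possibly zero, satisfying stability and the ordinary and triality-twisted character identities. They are unitary when $\psi_v$ is bounded on the Weil group.*
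3. *Arthur's multiplicity formula holds:*
$$L^2_c\cong\bigoplus_{\rho=(\rho_v)}m_\psi(\rho)\bigotimes_v\pi_{\psi_v}(\rho_v),\qquad m_\psi(\rho)=\frac1{|\mathcal S_\psi|}\sum_{x\in\mathcal S_\psi}\varepsilon_\psi(x)\prod_v\operatorname{tr}\rho_v(x),$$
*where $\rho_v$ is trivial for almost all $v$.*

**Theorem B.** *Let $\pi$ be a discrete automorphic representation of $G$, with family $c$. Then $c$ has a parameter $\Psi$, and exactly one of the following holds.*

1. *$c$ is a discrete parameter.*
2. *$\Psi$ is generic and $1\not\subset\Psi$. In this case $\pi$ is cuspidal, it has no weak transfer to $\mathrm{GL}_7$, and $L^S(s,\pi,\mathrm{Std})$ has a simple zero at $s=1$.*

Thus Theorem A describes every discrete automorphic representation that transfers weakly to $\mathrm{GL}_7$. This includes all CAP representations.

**Corollary C.** *Let $f$ be a cuspidal eigenform of weight $2k$ for $\mathrm{SL}_2(\mathbb Z)$. Its long root class $L^2_c$ is a single cuspidal representation, with multiplicity one. It is unramified at all primes, and its real component is the quaternionic discrete series of weight $k$.*

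The proof of Theorem B needs the following result.

**Theorem D.** *Let $R$ be any unitary cuspidal representation of $\mathrm{GL}_3$. There is an isobaric sum of unitary cuspidal representations on $\mathrm{GL}_8$ whose local parameter is $\mathrm{Ad}\,R_v$ at every place where $R_v$ is not a discrete series. The exponents of $R_v$ are at most $\frac14-\frac1{130}$ in absolute value at every place.*

### 1.3. Previous work

The following cases of the multiplicity formula were known.

- Takanashi [T1] proved it for the generic endoscopic parameters. We quote this case.
- Gan–Gurevich [GG1] proved it for short root parameters, with packets defined by theta lifting. They also studied CAP representations in [GG2].
- Gan–Gurevich–Jiang [GGJ] and Gan [G1] computed the multiplicities of the theta-defined subregular packets. Gan showed that some of these packets fill their near equivalence classes.
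- Bakić–Horawa–Li-Huerta–Sweeting [BHLS] treated long root parameters with $\sigma$ dihedral, under further hypotheses.

What is new in Theorem A is the stable case, the long root case for every $\sigma$, and the full near equivalence class for every $E$. The proof also constructs the archimedean packets with their character identities, and shows that the packets of [T2] are the ones that occur globally.

A classification for $G_2$ is the announced goal of work in progress by Gan, Shin and Takanashi (see [G2]). A coarse version is given in [DPW].

Gan [G2] proved the weak adjoint lift, and the bound at unramified places, when $R$ has a discrete series component. He sketched the removal of this hypothesis and deferred the details. We claim no priority for the weak lift, but we give a complete proof and add the local compatibility.

We compare trace formulas in the manner of Arthur [A1]. The canonical extensions come from [T1, T2]. The use of all three maps $\mathrm{SO}_8\to A$ comes from Chenevier–Lannes and Chenevier–Gan [CG].

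**What is not proved.** Arthur's conjecture predicts that case 2 of Theorem B never occurs, and we have not shown this. The difficulty is that $G_2(\mathbb C)$ and $\mathrm{PGL}_3(\mathbb C)$ share a maximal torus in $\mathrm{Spin}_8(\mathbb C)$, so Satake classes do not separate their contributions.

## 2. Results used

We use the stabilized trace formulas [MW1] and Arthur's classification for $\mathrm{SO}_8$ [A1, AGIKMS]. The twisted weighted fundamental lemma, on which these and [T1, T2] depend, is supplied by [HD]. Transfer factors are Whittaker normalized.

### 2.1. Triality

The pinned automorphisms of $A$ form a group $S_3$, containing triality $\theta$ and involutions $s_1,s_2,s_3$. There are three isogenies $q_i:\mathrm{SO}_8\to A$, permuted by $\theta$. The involution $s_i$ induces the outer automorphism on the source of $q_i$.

The $q_i$ are dual to the eight-dimensional representations $V_i$ of $\mathrm{Spin}_8(\mathbb C)$, and $V_i(c)=c^\sharp$ for every family $c$. The dual groups of all endoscopic groups below share a maximal torus with $G_2(\mathbb C)$. Their Satake families therefore define families in our sense.

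The image of $\mathrm{SO}_8(F_v)$ under $q_i$ is the kernel of a similitude map $\mathrm{sim}_i:A(F_v)\to F_v^\times/F_v^{\times2}$. For quadratic $\omega$ put $\omega^{(i)}=\omega\circ\mathrm{sim}_i$. Then $\omega^{(1)}\omega^{(2)}\omega^{(3)}=1$. Twisting by $\omega^{(1)}$ fixes $V_1$ and twists $V_2,V_3$ by $\omega$.

Pullbacks of irreducible representations by $q_i$ are multiplicity free. Two such pullbacks share a constituent only if the representations differ by some $\omega^{(i)}$. If $x$ is a product of characters of this form, then
$$\pi'\text{ and }\pi'\otimes x\text{ both }\theta\text{-invariant}\ \Longrightarrow\ \pi'\otimes x\cong\pi'.\tag{1}$$
Indeed, $x\cdot\theta x=\theta^2x$ fixes $\pi'$, and hence so does $x$.

An $S_3$-invariant irreducible $\pi'$ extends to $A(F_v)\rtimes S_3$, uniquely up to the sign character. It therefore has a *canonical* $\theta$-twisted character $\tilde\Theta_{\pi'}$ [T2, §1.5].

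### 2.2. Local transfer

The proper elliptic endoscopic groups of $G$ are $\mathrm{SO}_4$ and $\mathrm{PGL}_3$. We write $e$ for spectral transfer from them. The elliptic endoscopic groups of $A\rtimes\theta$ are $G$, $\mathrm{SO}_4$ and $\mathrm{SL}_3$, and these data have no outer automorphisms [G2, §3]. We write $t$ for twisted transfer from them.

Let $S_\varphi$ be the stable standard character of an $L$-parameter $\varphi$. The span of the twisted characters of $A(F_v)$ is a direct sum $D_v=\bigoplus_rD_v(r)$. Here $D_v(r)$ is spanned by the twisted characters of standard modules whose pullback by $q_1$ has eight-dimensional $L$-parameter $r$.

**(L1)** For a tempered parameter $\varphi$ of $G$, one has $S_\varphi=\sum\dim\rho_\pi\,\Theta_\pi$. The transfer from the endoscopic group of $s$ is $\sum\operatorname{tr}\rho_\pi(s)\Theta_\pi$ [Sh, T1]. The $S_\varphi$, for all $\varphi$, are a basis of the stable virtual characters. At finite places this follows from the preceding identities and [A2].

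**(L2)** Transfer commutes with parabolic induction. The proper Levi subgroups of the endoscopic groups identify with $T,M_1,M_2$. These correspond to the $\theta$-stable standard Levi subgroups of $A$ of types $\emptyset,A_1,A_1^3$. On them, transfer is an explicit bijection $\tau\mapsto\tau'$ onto the $\theta$-invariant irreducible representations. The same formulas apply to automorphic representations [T2, §5.1], [G2, §3].

**(L3)** The transfer $t(S_\varphi)$ is a nonempty sum, with coefficients one, of canonical twisted characters of distinct standard modules with parameter $\varphi^\sharp$. If $\varphi$ comes from a parameter $\varphi'$ of $\mathrm{SO}_4$, then $t(S_{\varphi'})$ is the same sum with signs, and the generic member has sign $+$.

At finite places this is [T1]. At real places it is [KM] for discrete parameters, and it passes to limits of discrete series by translation [Me]. The other cases follow from (L2).

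The map $\varphi\mapsto\varphi^\sharp$ is injective, by results of Griess and Larsen (see [T1, §2]). Hence $t$ is injective on stable virtual characters $S$ of $G$, and
$$0\ne t(S)\in D_v(r)\ \Longrightarrow\ S\in\mathbb C S_\varphi\text{ for a unique }\varphi\text{ with }\varphi^\sharp=r.\tag{2}$$

**(L4)** At finite places, transfer identifies the elliptic part of $D_v$ with the direct sum of the stable elliptic spaces of $G$, $\mathrm{SO}_4$ and $\mathrm{SL}_3$ [MW1, Ch. XI]. Thus each discrete parameter $\varphi'$ of $\mathrm{SO}_4$ or $\mathrm{SL}_3$ gives a linear form $\lambda_{\varphi'}$ on $D_v$. It equals $1$ on $t(S_{\varphi'})$ and kills the transfers of all other stable standard characters of the three groups.

**(L5)** A standard module of $\mathrm{SO}_8$, $A$ or $G$ is irreducible if its eight-dimensional parameter has exponents in $(-\frac12,\frac12)$ [SV, HM, MW2]. This applies to $\Psi_v$ when $\Psi$ is generic.

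### 2.3. Packets of $\mathrm{SO}_8$

We say that $\pi'$ *lies over* the Arthur packet $\Pi_{\Psi_v}$ if the constituents of $q_1^*\pi'$ belong to it. Suppose $1\subset\Psi$ and the packets $\Pi_{\Psi_v}$ are multiplicity free.

**(A1)** Their members are invariant under the outer automorphism. If $\Psi$ is discrete, a member $\pi$ of the global packet has multiplicity one when $\langle\cdot,\pi\rangle=\varepsilon_\Psi$, and zero otherwise [A1, Theorems 1.5.2, 2.2.4].

**(A2)** For an involution $s$ centralizing a parameter, let $\alpha(s)$ be the determinant of the part on which $s=-1$. For $g\in A(F_v)$,
$$\langle s,\pi^g\rangle=\alpha(s)(\mathrm{sim}_1g)\,\langle s,\pi\rangle .$$
This is the equivariance of transfer factors. If $\Psi$ is generic, every $\pi'$ over $\Pi_{\Psi_v}$ is $s_1$-invariant. The latter is [X, §4], applied to the reflection in the summand $1$, together with the Langlands classification.

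**(A3)** Let $X$ be the group of quadratic characters of $\mathbb A^\times$, acting through $\mathrm{sim}_1$. Let $Y\subset X$ be the Hecke characters, and $X(\pi')$ the stabilizer of $\pi'$. If $\pi\subset q_1^*\pi'$, then [X, §5]
$$\sum_{\omega\in X/YX(\pi')}m(\pi'\otimes\omega^{(1)})=\sum_{g\in\Gamma}m(\pi^g).$$
Here $\Gamma=A(\mathbb A)/A(F)\mathrm{Stab}(\pi)$, which is dual to $Y\cap X(\pi')$.

### 2.4. Trace formulas

The $c$-components of the two stabilized trace formulas are
$$L_c+P_c=S_c+\tfrac12e(S_c^{\mathrm{SO}_4})+\tfrac13e(S_c^{\mathrm{PGL}_3}),\tag{3}$$
$$\tilde L_c+\tilde P_c=t(S_c)+\tfrac12t(S_c^{\mathrm{SO}_4})+t(S_c^{\mathrm{SL}_3}).\tag{4}$$
Here $L_c$ is the character of $L^2_c$, and $\tilde L_c$ is the twisted trace on the discrete spectrum of $A$. The same stable distribution $S_c$ on $G$ occurs in both formulas.

For fixed level and infinitesimal character the sums are finite, compatibly with transfer. We may therefore compare coefficients of characters one place at a time.

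The Levi term is
$$P_c=\sum_{M\neq G}\frac1{|W(M)|}\sum_{w}\frac1{|\det(w-1)_{\mathfrak a_M}|}\sum_{\tau=w\tau}\operatorname{tr}\big(M(w)\,\mathrm{Ind}\,\tau\big).$$
The sum is over *regular* $w\in W(M)$, meaning those with nonzero determinant, and over unitary discrete $\tau$ with family $c$. The operators $M(w)$ are unitary. The term $\tilde P_c$ is the same sum over proper Levi subgroups $L$ of $A$, with $w$ in the twisted Weyl set.

By Arthur's classification, if $\tilde L_c+\tilde P_c\ne0$ then $c$ has a parameter $\Psi$. Every representation that occurs pulls back into the packets $\Pi_{\Psi_v}$ under each $q_i$. Moreover $\tilde P_c=0$ if $\Psi$ is discrete, and $\tilde L_c=0$ otherwise. By (L5),
$$\tilde L_c+\tilde P_c\in\bigotimes_vD_v(\Psi_v)\quad\text{if }\Psi\text{ is generic}.\tag{5}$$

Call $c$ *cubic* if $\Psi=2\cdot1\boxplus3\chi\boxplus3\chi^{-1}$ with $\chi^3=1$, allowing $\chi=1$. This is a Levi family. The endoscopic terms are as follows.

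**(E1)** $S^{\mathrm{SO}_4}$ is a combination of the stable characters of pairs $(\sigma_1,\sigma_2)$. The coefficient is positive if both are cuspidal. It is $1$ if one is a character of $\mathrm{GL}_2$ and the other is discrete. All other pairs come from proper Levi subgroups. See [LL, R], [A1, Theorem 4.1.2] and its refinement in [T1].

**(E2)** $S^{\mathrm{PGL}_3}$ is the trace on the discrete spectrum plus torus terms. The torus terms have cubic families, since the only regular Weyl elements are $3$-cycles.

**(E3)** $S^{\mathrm{SL}_3}$ is the trace on the discrete spectrum plus terms from the split torus and the endoscopic tori. The families of these extra terms are cubic, or come from a cuspidal $R$ with $R\cong R\otimes\chi$ for some $\chi\ne1$. The trivial representation has $\Psi=[5]\boxplus[3]$.

## 3. Two preliminary lemmas

**Lemma 1.** *If $(M,\tau)$ contributes to $P_c$, then $\tau$ is self-dual or $c$ is cubic. If $(L,\tau')$ contributes to $\tilde P_c$ and $1\subset\Psi$, then one of the following holds:*

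- *$(L,\tau')$ is conjugate to the transfer of a self-dual $(M,\tau)$;*
- *$L$ is the torus and $c$ is cubic;*
- *$L$ has type $A_2$, and $\Psi=R\boxplus R^\vee\boxplus1\boxplus1$ with $R$ discrete on $\mathrm{PGL}_3$.*

*Proof.* For $G$, a regular element has a power equal to $-1$ or to a rotation of order $3$. This gives the first assertion.

The $\theta$-stable conjugacy classes of proper Levi subgroups of $A$ have types $\emptyset,A_1,A_1^3,A_2$. For $A_1^3$, the group $W(L)$ has order $2$. For $A_1$ it is $(\mathbb Z/2)^3$, with the factors permuted by $\theta$. In both cases each regular twisted element is conjugate to $-\theta$, and $|\det(w-1)|=2$. A representation fixed by $-\theta$ is fixed by $\theta$ and by $-1$, so (L2) applies.

For the torus, use the list of elliptic classes in $W(F_4)=W(D_4)\rtimes S_3$. A regular $w$ is conjugate to $-\theta$, or has characteristic polynomial $\Phi_{12}$, $\Phi_6^2$ or $\Phi_3^2$. For the first two polynomials $\det(w-1)=1$, so $\tau'$ is trivial.

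For $\Phi_3^2$, the parameter takes values in $\hat T^w\cong(\mathbb Z/3)^2$, and $1-w$ multiplies squared lengths by $3$. The weights of $V_1$ and their nonzero differences have squared lengths $1,2,4$. So the weights restrict to the eight nontrivial characters of $\hat T^w$. If $1\subset\Psi$, the parameter has image of order at most $3$, and $c$ is cubic.

For $A_2$, the first two standard parameters have the form
$$R\boxplus\chi\boxplus(\text{dual}),\qquad R\chi\delta^{-1}\boxplus\delta\boxplus(\text{dual}),\qquad \delta^2=\chi\omega_R,$$
with $R$ discrete on $\mathrm{GL}_3$. Both equal $\Psi$. Hence $\chi=\delta=1$ and $\omega_R=1$. ∎

**Lemma 2.** *Suppose the family of a cuspidal $R$ on $\mathrm{GL}_3$, defined by $c^\sharp=\mathrm{Ad}\,c(R)$, has a parameter $\Psi$. Then $\Psi$ is generic and $1\not\subset\Psi$. If a character $\chi$ occurs in $\Psi$, then $R\cong R\otimes\chi$.*

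*Proof.* By Rankin–Selberg theory, $|\operatorname{tr}c(R_v)|\le2$ for infinitely many $v$. At such a place all coefficients of the characteristic polynomial have modulus at most $2$, by unitarity. The Satake eigenvalues therefore have modulus in $[\frac13,3]$. For large $q_v$, no two eigenvalues of $c_v^\sharp$ have ratio $q_v$. Thus $\Psi$ is generic.

The other assertions follow from the order of the pole at $s=1$ of
$$L^S(s,R\times R^\vee\otimes\chi^{-1})=L^S(s,\Psi\otimes\chi^{-1})L^S(s,\chi^{-1}).\qquad∎$$

In particular, if $1\subset\Psi$ and $c$ is not cubic, then $S_c^{\mathrm{SL}_3}=0$.

## 4. Proof of Theorem D

Suppose first that $R\cong R\otimes\chi$ with $\chi\neq1$. Then $R$ is induced from a character $\mu$ of a cyclic cubic extension with group $\langle\gamma\rangle$. The required lift is
$$\chi\boxplus\chi^2\boxplus\mathrm{AI}(\mu^\gamma/\mu)\boxplus\mathrm{AI}(\mu/\mu^\gamma).$$

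Now assume $R$ has no self-twist, and let $c$ be its family. By Lemma 2, $c$ is not a Levi family, does not come from $\mathrm{SO}_4$ or $\mathrm{PGL}_3$, and supports none of the extra terms in (E3). Hence $S_c=L_c$, and $S_c^{\mathrm{SL}_3}$ is a trace on cusp forms. Since this trace is stable,
$$S_c^{\mathrm{SL}_3}=\sum_{\varphi'}b(\varphi')\bigotimes_vS_{\varphi'_v},\qquad b(\varphi')\ge0 .$$
The sum is over packets of cuspidal $R'$ with family $c$, and the packet of $R$ has $b>0$.

Let $V$ be the set of places where $R_v$ is a discrete series. These places are finite. The set $V$ is the same for every $R'$. Indeed, $R'_v$ is a discrete series exactly when $\gamma(s,R'_v\times R_v'^\vee)$ has a simple zero at $0$. The order of this zero is determined by $c$, through the functional equations twisted by characters highly ramified at the other bad places.

For $v\notin V$, (L2) gives $t(S_{\varphi'_v})=t(S_{\varphi_v})$, where $\varphi_v$ is a parameter of $G$ with $\varphi_v^\sharp=\mathrm{Ad}\,\varphi'_v$. Apply to (4) the forms of (L4) attached to $R_v$, for all $v\in V$. The right side becomes $t(Q)$, where
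$$Q=\epsilon L_c+\sum_{\varphi'}b(\varphi')\bigotimes_{v\notin V}S_{\varphi_v}.$$
Here $\epsilon=1$ if $V$ is empty and $\epsilon=0$ otherwise. The sum is now over those $\varphi'$ that agree with $R$ on $V$.

Every term of $Q$ is a nonnegative combination of irreducible characters, so $Q\ne0$. Since $t$ is injective, the left side of (4) is nonzero. Thus $c$ has a parameter $\Psi$, which is generic by Lemma 2.

By (5) and (2), $Q$ is a multiple of $\bigotimes_{v\notin V}S_{\varphi_v^0}$, where $(\varphi_v^0)^\sharp=\Psi_v$. By (L5), all constituents of $S_{\varphi_v^0}$ have parameter $\varphi_v^0$. The term of $R$ has a constituent with parameters $(\varphi_v)$, and nothing cancels in $Q$. Hence $\mathrm{Ad}\,R_v=\Psi_v$ for $v\notin V$.

Finally, a non-tempered $R_v$ has exponents $(a,0,-a)$, so $2a$ is an exponent of $\Psi_v$. By [LRS, MS], $2|a|\le\frac12-\frac1{65}$. ∎

## 5. Multiplicities on $\mathrm{PGSO}_8$

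**Lemma 3.** *Let $c$ have a discrete parameter $\Psi$ containing $1$, with multiplicity free local packets. Let $\pi'$ be an irreducible representation of $A(\mathbb A)$ with family $c$, lying over these packets. Then*
$$\sum_{\omega\in X/YX(\pi')}m(\pi'\otimes\omega^{(1)})=\begin{cases}1&\text{if }\langle\cdot,\pi'\rangle=\varepsilon_\Psi\text{ on }\ker\alpha,\\0&\text{otherwise.}\end{cases}$$
*If $\pi'$ occurs in the discrete spectrum and is $S_3$-invariant, it contributes exactly $\bigotimes_v\tilde\Theta_{\pi'_v}$ to $\tilde L_c$.*

*Proof.* By (A2) and multiplicity freeness, $\alpha(\mathcal S_\Psi)\subset Y\cap X(\pi')$.

Conversely, let $1\ne\omega\in Y\cap X(\pi')$. Looking at $V_2$ gives $\Psi\otimes\omega=\Psi$. Since $1\subset\Psi$, also $\omega\subset\Psi$. Then $\omega=\alpha(s)$, where $s$ is $-1$ on $\omega\boxplus1$.

Thus $\Gamma$ is dual to $\mathcal S_\Psi/\ker\alpha$. By (A2), the characters $\langle\cdot,\pi^g\rangle$, for $g\in\Gamma$, run exactly once over the extensions of $\langle\cdot,\pi\rangle|_{\ker\alpha}$. Now apply (A1) and (A3).

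For the last assertion, $S_3$ acts on automorphic forms and preserves the unique copy of $\pi'$. This extends $\pi'$ to $A(\mathbb A)\rtimes S_3$, so $\theta$ acts canonically. ∎

## 6. Theorem A for stable parameters

Let $c$ be stable. Its parameter is discrete, so $c$ is not a Levi family. By (E1)–(E3) and Lemma 2, formulas (3) and (4) reduce to
$$L_c=S_c,\qquad\tilde L_c=t(S_c).$$

Choose a discrete automorphic $\pi'$ on $A$ with family $c$. Each pullback $q_i^*\pi'$ has parameter $\Psi$. Applying (A2) for $i=1,2,3$ shows that every $\pi'_v$ is $S_3$-invariant. By Lemma 3, $\bigotimes\tilde\Theta_{\pi'_v}$ has coefficient $1$ in $\tilde L_c$. In particular $S_c\neq0$.

By (5) and (2), there are unique parameters $\psi_v$ with $\psi_v^\sharp=\Psi_v$, and $S_c=a\bigotimes S_{\psi_v}$ for a scalar $a$. By (L3), the coefficient of $\pi'$ in $\bigotimes t(S_{\psi_v})$ is $0$ or $1$. Hence $a=1$.

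So $L_c=\bigotimes S_{\psi_v}$. By (L1) and (L5), this is the multiplicity formula with $\mathcal S_\psi=1$. ∎

## 7. Theorem A for non-generic parameters

For the regular parameter, $L^2_c$ consists of the constants, by strong approximation. Formula (4) over $\mathbb Q$ and $\mathbb Q(i)$, with [T2] at finite places, gives the archimedean twisted identity. From now on $\psi$ is a root or subregular parameter.

### 7.1. Local lemmas

If $\sigma_v$ is a principal series $\chi\boxplus\chi^{-1}$, then $|\mathrm{Re}\,\chi|<\frac16$ by [KS]. The root parameter $\psi_v$ then comes from $\tau=\chi\circ\det$ on $M_1$ or $M_2$.

**Lemma 4.** *For such $\tau$, the representation $\mathrm{Ind}^A\tau'$ is irreducible. If $\chi^2=1$, so is $\mathrm{Ind}^G\tau$.*

*Proof.* Write the induced representation as a quotient of a principal series. On each coroot outside the Levi subgroup, the inducing character is $\chi^{\pm2}$, or $\chi^j|\cdot|^{k/2}$ with $j\in\{\pm1,\pm3\}$ and $k$ odd.

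Suppose we are not in the case where $v$ is complex and $\chi$ is unitary and nontrivial. Then the normalized rank one operators for these coroots are isomorphisms. The tempered part of the Langlands data is irreducible, since it is a unitary principal series of a quotient of a product of general linear groups. Factor the long intertwining operator into rank one operators. Its image, the Langlands quotient, is then isomorphic to the representation in question.

The excluded case concerns only $A$. It follows from the irreducibility theorem of [MR1]. ∎

Let $\Sigma_v$ be the set of $\theta$-invariant irreducible representations of $A(F_v)$ lying over $\Pi_{\Psi_v}$.

**Lemma 5.**

1. *$\Pi_{\Psi_v}$ is multiplicity free, and the members of $\Sigma_v$ are $S_3$-invariant.*
2. *If $\pi'\in\Sigma_v$ and the constituents of $q_2^*(\pi'\otimes\omega^{(1)})$ lie in $\Pi_{\Psi_v}$, then $\pi'\otimes\omega^{(1)}\cong\pi'$.*

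*Proof.* (1) Multiplicity freeness is [Mœ1] at finite places, [MR1] at complex places, and [Mœ2] in the real subregular case. When $\sigma_v$ is a principal series it follows from Lemma 4.

Let $\sigma_v$ be a real discrete series. By [MR2], the packet is a sum of modules $A_{\mathfrak q}(\lambda)$ attached to distinct conjugacy classes of $\mathfrak q$. They are in the weakly good range, except for the short root parameter in weight $2$. There they are weakly fair, and the moment map is birational onto the closure of the orbit $[3,3,1,1]$, which is normal by Kraft–Procesi. In either case the nonzero modules are irreducible and pairwise distinct [V].

If $\pi'\in\Sigma_v$, then $s_1\pi'$ is $\theta$-invariant. By (A1) it is a twist of $\pi'$. So $s_1\pi'\cong\pi'$ by (1).

(2) There is nothing to prove at complex places. Suppose $v$ is real and $\mathrm{sgn}\oplus1\subset\Psi_v$. Then (A2) shows that $\mathrm{sgn}^{(1)}$ fixes $\pi'$. This covers $E_v=\mathbb R\times\mathbb C$ and the long root case with $\sigma_v$ discrete.

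In the remaining cases, we claim that each member of $\Pi_{\Psi_v}$ lies under a member of $\Sigma_v$.

- At finite places this is [T2, §12].
- For principal series $\sigma_v$ it is Lemma 4.
- In the real short root case, the modules above are restricted from the $A_{\mathfrak q}(\lambda)$ attached to the $\theta$-invariant parameter $\psi_v$ of $A(\mathbb R)$. There are two conjugacy classes of such $\mathfrak q$. So $\theta$, having order $3$, fixes both modules.
- For $E_v=\mathbb R^3$, the packet is the restriction of the $\theta$-invariant representation $\mathrm{Ind}_L^A1$, with $L$ of type $A_2$. It suffices to show that this has length at most $2$.

For the last point, every irreducible module with infinitesimal character $(1,1,0,0)$ has Gelfand–Kirillov dimension at least $9$ [BV], which is that of the induced representation. The moment map for the variety of real isotropic $3$-spaces meets only the split form of the orbit $[3,3,1,1]$. Its fibres there have two points, the isotropic lines in the plane of the two trivial blocks. So the wave front cycle is twice one orbit [Ba], and the length is at most $2$.

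By the claim, $\pi'\otimes\omega^{(1)}\eta^{(2)}\in\Sigma_v$ for some quadratic $\eta$. By (1), $\omega^{(1)}\eta^{(2)}$ fixes $\pi'$. Applying $s_2$, so does $\omega^{(3)}\eta^{(2)}$. Their product $\omega^{(2)}$ therefore fixes $\pi'$, and hence so does $\omega^{(1)}$. ∎

### 7.2. The twisted spectral side

Let $s$ be an involution in $\mathcal S_\psi$, if there is one. For $x\in\{1,s\}$ put
$$Z_v^x=\sum_{\pi'\in\Sigma_v}\langle xs_\psi,\pi'\rangle\,\tilde\Theta_{\pi'}.$$

**Proposition 6.** *One has*
$$\tilde L_c+\tilde P_c=\frac{\varepsilon_\psi(s_\psi)}{|\mathcal S_\psi|}\bigotimes_vZ_v^1+\frac\kappa2\bigotimes_vZ_v^s .$$
*The second term is absent if there is no $s$. Otherwise $\kappa=\pm1$, and $\kappa=1$ unless $E=F^3$.*

*Proof.* **Discrete $\Psi$.** This is the case of root parameters, of $E=F\times K$ with $K$ a field, and of non-Galois cubic fields $E$.

Inspecting determinants shows that $\ker\alpha=\mathcal S_\psi$. Arthur's sign on a summand $\mu_i[d_i]$ is $\prod_{j\neq i}\varepsilon(\frac12,\mu_i\times\mu_j)^{\min(d_i,d_j)}$. Its restriction to $\mathcal S_\psi$ is $\varepsilon_\psi$. For long roots this uses $\sigma\otimes\mathrm{Ad}\,\sigma=\mathrm{Sym}^3\sigma\oplus\sigma$.

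By Lemma 3, it is enough to show that every $\pi'\in\bigotimes\Sigma_v$ satisfying the sign condition occurs in the discrete spectrum. The same lemma gives a discrete automorphic twist $\pi''=\pi'\otimes\omega^{(1)}$ with $\omega\in X$.

The parameter $\Psi'$ of $q_2^*\pi''$ has Satake classes $\omega_vc_v^\sharp$. Write $\Psi=\boxplus_d\,\mu_d[d]$ and $\Psi'=\boxplus_d\,\mu'_d[d]$, with isobaric $\mu_d,\mu'_d$. Their exponents lie in $(-\frac12,\frac12)$, so a Satake class determines this decomposition. Thus $\mu'_{d,v}=\mu_{d,v}\otimes\omega_v$ almost everywhere.

We claim that $\Psi'=\Psi\otimes\eta$ for some $\eta\in Y$. For short roots take $\eta=\mu'_3$.

In the other cases let $\mu$ be $\sigma$ or $\rho_E$, and let $\mu'$ be the corresponding part of $\Psi'$. They have the same adjoint lift and central character. So $\mu'=\mu\otimes\eta$ with $\eta^2=1$. This is [R] in the cuspidal case and is elementary otherwise. If $\omega_v\neq\eta_v$ at an unramified place, then $\mu_v$ has trace zero, and $c_v^\sharp$ is conjugate to $-c_v^\sharp$. The claim follows.

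Replace $\pi''$ by $\pi''\otimes\eta^{(1)}$. Now $q_2^*\pi''$ has parameter $\Psi$. Lemma 5(2), applied at every place, gives $\pi''\cong\pi'$.

**$E=F^3$ or a cyclic cubic field.** Here $\Psi=\chi[3]\boxplus\chi^{-1}[3]\boxplus1\boxplus1$ with $\chi^3=1$. Only the Levi subgroup $L$ of type $A_2$ contributes, through a character $\tau'$ and its inverse.

We have $W(L)=\{\pm1\}$. The twisted Weyl set is $\{w,-w\}$, where $w$ is a rotation of order $3$. The determinants are $3$ and $1$. The element $w$ fixes $\tau'$, and $-w$ does so only if $\chi=1$. Hence $\tilde P_c$ equals
$$\tfrac13\operatorname{tr}(M(w)\,\mathrm{Ind}\,\tau')\quad(\chi\ne1),$$
$$\tfrac16\operatorname{tr}(M(w)\,\mathrm{Ind}\,\tau')+\tfrac12\operatorname{tr}(M(-w)\,\mathrm{Ind}\,\tau')\quad(\chi=1).$$

The representation $\mathrm{Ind}\,\tau'_v$ is multiplicity free, and its $\theta$-invariant constituents form $\Sigma_v$. This is immediate at complex places. Elsewhere it follows from (1), because the length is at most $2$, by [T2, §7] and the proof of Lemma 5.

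The Weyl group of $L$ in $A\rtimes S_3$ is dihedral of order $12$. The stabilizer of $\tau'$ contains a subgroup that contains $w$ and maps isomorphically onto $S_3$. Its intertwining operators extend $\mathrm{Ind}\,\tau'$ to $A(\mathbb A)\rtimes S_3$. So the trace with $M(w)$ is $\bigotimes Z_v^1$.

When $\chi=1$, Arthur's intertwining relation [A1, §2.4] shows that $M(-1)$ acts on $\pi'$ by $\kappa\langle s,\pi'\rangle$, for a fixed sign $\kappa$. This gives the second term. ∎

### 7.3. Comparison

For $1\neq x\in\mathcal S_\psi$, let $U_v^x$ be the stable character attached to $\psi_v$ on the endoscopic group of $x$. In the root cases it is the pullback of $\sigma_v$ along a projection $\mathrm{SO}_4\to\mathrm{PGL}_2$. In the subregular case it is a one-dimensional character.

The family $c$ is not a Levi family. By (E1)–(E3) and Lemma 2, the trace formulas are
$$L_c=S_c+\frac1{|\mathcal S_\psi|}\sum_{x\ne1}\bigotimes_ve(U_v^x),\qquad \tilde L_c+\tilde P_c=t(S_c)+\frac12\bigotimes_vt(U_v^s).\tag{6}$$
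The last term is again absent if there is no $s$.

We claim that at every place there is a stable virtual character $S_v$ of $G(F_v)$, depending only on $\psi_v$, such that
$$Z_v^1=t(S_v),\qquad Z_v^s=t(U_v^s).\tag{7}$$
For principal series $\sigma_v$, take $S_v=\Theta_{\mathrm{Ind}\,\tau}$ and use Lemma 4. In the other cases at finite places, (7) is [T2, Theorem 12.3].

For the remaining archimedean parameters, choose an auxiliary global parameter over $\mathbb Q$ or $\mathbb Q(i)$ with the given component at infinity. In the root cases, take a newform of the given weight and large prime level $u$. In the subregular case, take $E=F\times K$ for a suitable quadratic field $K$, and let $u$ be any finite place.

The standard expansion of $U_u^s$ contains a discrete $S_{\varphi'}$ with coefficient $\pm1$. Apply $\lambda_{\varphi'}$ to the second formula in (6), using Proposition 6. This kills the terms $t(S_c)$ and $\bigotimes Z_v^1$. Cancelling the nonzero finite factors gives $Z_\infty^s=t(U^s_\infty)$. Subtracting these equal terms shows that $Z_\infty^1$ is a transfer from $G$. This proves (7).

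Return to an arbitrary $\psi$. If $E=F^3$, the same linear form shows that $\kappa=1$. Proposition 6, (6), (7) and the injectivity of $t$ now give
$$S_c=\frac{\varepsilon_\psi(s_\psi)}{|\mathcal S_\psi|}\bigotimes_vS_v .$$
Put $T_v^1=S_v$, and $T_v^x=e(U_v^x)$ for $x\ne1$. Then
$$L_c=\frac1{|\mathcal S_\psi|}\sum_{x\in\mathcal S_\psi}\varepsilon_\psi(xs_\psi)\bigotimes_vT_v^x.\tag{8}$$

At finite places, [T2] gives
$$T_v^x=\sum_\rho\operatorname{tr}\rho(xs_\psi)\,\Theta_{\pi_{\psi_v}(\rho)}.\tag{9}$$
At archimedean places, *define* the virtual characters $\Theta_{\pi_{\psi_v}(\rho)}$ by (9), with $x$ running over $\mathcal S_{\psi_v}$. Substituting (9) into (8) gives the multiplicity formula as an identity of characters.

It remains to show that these archimedean virtual characters are characters of representations. For principal series $\sigma_v$ we get the semisimplification of $\mathrm{Ind}\,\tau$.

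Otherwise take the auxiliary parameter above, using $E=F^3$ if $E_\infty$ is split. Choose $u$ so that $\mathcal S_\psi\cong\mathcal S_{\psi_\infty}\cong\mathcal S_{\psi_u}$. Given $\rho$, put $\rho_u=\varepsilon_\psi\otimes\rho^\vee$, and take $\rho_v$ trivial at the other finite places.

Choose a constituent $\pi_v$ of each $\pi_{\psi_v}(\rho_v)$ for $v$ finite. By the explicit lists in [T2], it exists and occurs exactly once in its packet. The coefficient of $\bigotimes_{v<\infty}\pi_v$ in $L_c$ is therefore $\Theta_{\pi_{\psi_\infty}(\rho)}$. So this is the character of a unitary representation.

Together with §6 and [T1], this proves Theorem A. ∎

### 7.4. Proof of Corollary C

The real parameter has regular infinitesimal character. Its Adams–Johnson packet consists of a Langlands quotient $J$ and the quaternionic discrete series $D$ of weight $k$ [Mun, §3]. By [AJ], $e(U^s_\infty)=\pm(\Theta_J+\Theta_D)$, and $\Theta_J-\Theta_D$ is stable.

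By (9), $\pi_{\psi_\infty}(1)\oplus\pi_{\psi_\infty}(\mathrm{sgn})=J\oplus D$. Since $\Theta_D$ is not stable, $S_\infty=\pm(\Theta_J-\Theta_D)$. The sign is $+$ by (7), because $s_\psi$ pairs trivially with the $L$-packet inside $\Pi_{\Psi_\infty}$ [A1, Proposition 7.4.1]. So $\pi_{\psi_\infty}(\mathrm{sgn})=D$.

The finite packets are unramified singletons, and
$$\varepsilon(\tfrac12,\mathrm{Sym}^3\sigma)=i^{6k-2}\,i^{2k}=-1 .$$
Theorem A therefore selects $D$, with multiplicity one. The representation is cuspidal by Wallach's theorem, since $D$ is tempered. ∎

## 8. Levi families do not occur

The idea is to bound each multiplicity by a number less than one. This avoids computing the intertwining operators.

**Proposition 7.** *If $c$ is a Levi family, then $L^2_c=0$.*

*Proof.* The parameter $\Psi$ contains $1$ and is not discrete, so $\tilde L_c=0$. It has at most one summand that is discrete on $\mathrm{GL}_3$. Hence the Levi subgroup of type $A_2$ does not contribute, and $\mathrm{PGL}_3$ and $\mathrm{SL}_3$ contribute only if $c$ is cubic.

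**Non-generic $\Psi$.** Here $c$ comes from $\tau=\chi\circ\det$, and $\Psi$ determines $(M,\tau)$ up to duality. By (E1), $S_c^{\mathrm{SO}_4}$ is a multiple of the character induced from $\tau$. So (3), (4) and (L2) give
$$\tilde P_c=t(L_c+P_c).$$

If $\chi^2\neq1$, both Levi terms vanish by Lemma 1, and $L_c=0$. If $\chi^2=1$, Lemma 4 gives
$$P_c=p\,\Theta_{\mathrm{Ind}\,\tau},\qquad\tilde P_c=\tilde p\;t(\Theta_{\mathrm{Ind}\,\tau}),\qquad|p|\le\tfrac14,\quad|\tilde p|\le\tfrac12 .$$
The multiplicity of the irreducible representation $\mathrm{Ind}\,\tau$ is then the integer $\tilde p-p$, which must be $0$.

**Generic $\Psi$.** Any $\pi\subset L^2_c$ is cuspidal. Indeed, a residual representation has non-unitary cuspidal support, which contradicts the uniqueness of isobaric decompositions.

By Segal's theorem [Se], $L^S(s,\pi\otimes\chi,\mathrm{Std})$ has at most a simple pole at $s=1$ for cuspidal $\pi$. Suppose $c$ is cubic, or comes from a self-dual $\tau$ on $T$ or $M_1$. Then some character occurs at least twice in $\mathrm{Std}(c)$, giving a multiple pole. So $L^2_c=0$ in these cases.

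In the other cases, Lemma 1 leaves two possibilities. Either $P_c=\tilde P_c=0$, or $c$ comes from a self-dual cuspidal $\tau$ on $M_2$. In the second case $\Psi$ determines $\tau$, and each Levi term is a single trace with coefficient $\frac14$.

Let $\varphi_v$ be the local parameters of $c$. Write $S_c^{\mathrm{SO}_4}=\sum b(\varphi')\bigotimes S_{\varphi'_v}$. Each $\varphi'_v$ maps to $\varphi_v$, by the local compatibility of the adjoint and tensor product lifts for $\mathrm{GL}_2$. By (4), (5), (L3) and (2), $S_c=a\bigotimes S_{\varphi_v}$ for a scalar $a$.

Let $\tilde p$ be the coefficient of the generic member in $\tilde P_c$. Formula (4) gives
$$\tilde p=a+\tfrac12\sum b(\varphi'),\qquad|\tilde p|\le\tfrac14 .$$

Unitary principal and generalized principal series of $G_2$ are multiplicity free (Keys and Knapp; see [Mu]). So the characters $\rho_{\pi_v}$ in these packets are one-dimensional, and the coefficient $p(\pi)$ of $\pi$ in $P_c$ satisfies $|p(\pi)|\le\frac14$.

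By (3), only members $\pi$ of the global packet can occur. For these, (L1) gives
$$m(\pi)=\tilde p-p(\pi)-\tfrac12\sum_{\varphi'}b(\varphi')\big(1-\rho_\pi(s_{\varphi'})\big),$$
where $s_{\varphi'}$ is the involution defining the endoscopic group.

If $\varphi'$ comes from a Levi subgroup, the bracket vanishes. Otherwise $b(\varphi')>0$ by (E1), and the bracket is nonnegative. Hence $m(\pi)\le\frac12$, so $m(\pi)=0$. ∎

## 9. Proof of Theorem B

Suppose $L^2_c\ne0$.

If $c$ supports a Levi term of $G$, or a term from $\mathrm{SO}_4$, $\mathrm{PGL}_3$ or $\mathrm{SL}_3$, then it has a parameter. For $\mathrm{SL}_3$ this uses Theorem D. Otherwise (3) and (4) give $\tilde L_c+\tilde P_c=t(L_c)\neq0$, and again $c$ has a parameter $\Psi$. By Proposition 7, $c$ is not a Levi family.

**Generic $\Psi$ containing $1$.** Suppose $c$ is not endoscopic. By (E1)–(E3) and Lemmas 1 and 2, all Levi terms and all terms from the three smaller groups vanish. So $\tilde L_c=t(L_c)\ne0$, and $c$ is stable.

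**Generic $\Psi$ not containing $1$.** The function $L^S(s,\pi,\mathrm{Std})=L^S(s,\Psi)/\zeta_F^S(s)$ has a simple zero at $s=1$. A weak transfer to $\mathrm{GL}_7$ would force $1\subset\Psi$, by Jacquet–Shalika. Residual representations have such a transfer, so $\pi$ is cuspidal.

**Non-generic $\Psi$.** Write $\Psi=\boxplus_d\,\mu_d[d]$. Fix an unramified place, with residue field of order $q$. The nilpotent $N\in\mathfrak{so}_8$ of Arthur's $\mathrm{SL}_2$ lies in the $q$-eigenspace of $\mathrm{Ad}(c_v)$.

The $\mu_{d,v}$ have exponents in $(-\frac12,\frac12)$. So all eigenvalues of $\mathrm{Ad}(c_v)$ on $\ker(\mathrm{ad}\,N)$ have modulus greater than $q^{-1}$. By duality for the Killing form, the orbit of $N$ under the centralizer of $c_v$ is open in the $q$-eigenspace.

Since $\theta$ fixes $c_v$, it preserves this open orbit, and hence the nilpotent orbit of $N$. There are five nonzero $\theta$-stable nilpotent orbits. We treat them in turn, using that $c_v^\sharp$ has eigenvalues $t_1^{\pm1},t_2^{\pm1},t_3^{\pm1},1,1$ with $t_1t_2t_3=1$.

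*Orbit $[7,1]$.* Here $\Psi=\eta[7]\boxplus\eta$. The eigenvalue $1$ forces $\eta=1$, so $c$ is regular.

*Orbit $[5,3]$.* In the same way $\Psi=[5]\boxplus[3]$. Then $\pi_v$ is the spherical representation induced from $|\det|^{3/2}$ on $M_2$. It is not unitary [Mu], so this case does not occur.

*Orbit $[3,3,1,1]$.* Let $a,b$ be the eigenvalues of $\mu_{3,v}$. The eigenvalues of $c_v^\sharp$ with exponent greater than $\frac12$ are exactly $qa$ and $qb$. After renumbering and possibly inverting all $t_i$, we get $t_1=qa$ and $t_2^{-1}=qb$. Hence $t_3=b/a$ and $a\in\{a/b,\,b/a,\,1\}$.

Since $\mu_3$ is orthogonal, either $\{a,b\}=\{1,-1\}$ or $ab=1$. In the second case $a^3=1$. Now $\mu_3$ is of the form $\chi\boxplus\chi^{-1}$, or a sum of two distinct characters of order at most $2$, or induced from an anticyclotomic character $\chi$ of a quadratic extension. The local condition forces $\chi^3=1$ in the first and third cases. In the second it forces one character to be trivial. Thus $\mu_3=\rho_E$ for some $E$, and $c$ is subregular.

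*Orbit $[3,2,2,1]$.* Here $\Psi=\eta[3]\boxplus\sigma[2]\boxplus\eta$, with $\sigma$ of trivial central character. No eigenvalue of $\sigma[2]$ has modulus one, so $\eta=1$.

*Orbit $[2,2,1^4]$.* Let $a^{\pm1}$ be the eigenvalues of $\sigma=\mu_2$. We may take $t_1=q^{1/2}a$ and $t_2^{\pm1}=q^{1/2}a^{-1}$. Then $t_3$ is $q^{-1}$ or $a^{-2}$. The first is impossible for an eigenvalue of $\mu_{1,v}$. Hence $\mu_1=\mathrm{Ad}\,\sigma\boxplus1$.

In the last two cases $\sigma$ is cuspidal, because $c$ is not a Levi family. So $c$ is a short root or a long root parameter. ∎
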